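\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Vol}{Vol}

\begin{document}

\title{Eternal Ricci flows which are not solitons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ancient Ricci flows with positive curvature operator and a circle symmetry. To every convex polyhedron in $\R^{n-1}$, $n\ge3$, whose facet normals span, we associate such a flow on $S^n$ or $\R^n$. Its time slices stay within a bounded Gromov--Hausdorff distance of the polyhedra obtained by moving all facets inward at a common constant speed. For suitable unbounded polyhedra the flow exists for all real times and has uniformly bounded curvature, yet it is not a soliton. Hamilton's theorem on eternal solutions therefore fails in every dimension $n\ge 3$ if the scalar curvature is not assumed to attain its maximum.
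\end{abstract}

\maketitle

\section{Introduction}

\noindent A solution of the Ricci flow
\begin{equation}\label{rf}
\frac{\partial g}{\partial t}=-2\Ric(g)
\end{equation}
is \emph{ancient} if it is defined for all sufficiently negative times, and \emph{eternal} if it is defined for all $t\in\R$. Eternal solutions arise as blow-up limits at Type II singularities. The basic examples are the steady solitons, which move only by diffeomorphisms. Hamilton \cite{H93} proved that a complete, simply connected eternal solution with uniformly bounded curvature and positive curvature operator is a steady gradient soliton, \emph{provided that its scalar curvature attains its maximum over space and time}.

The proviso can be arranged in a blow-up argument, but it is not a natural property of a solution, and one is led to ask whether it is needed. It is not needed on surfaces, by work of Daskalopoulos and Sesum \cite{DS} and Chu \cite{Chu}. Nor is it needed for noncollapsed solutions in dimension three, by Brendle's classification \cite{Brendle}. To our knowledge the general question has remained open in every dimension $n\ge3$. Its counterpart for convex mean curvature flow was a conjecture of White, which Bourni, Langford and Tinaglia \cite{BLT} disproved by constructing ancient solutions out of polytopes. We prove the following.

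\begin{theorem}[Eternal solutions]\label{thm1}
For every $n\ge3$ there is a complete Ricci flow $g(t)$, $t\in\R$, on $\R^n$ with positive curvature operator and $\sup_{\R^n\times\R}|\Rm|<\infty$, no two of whose time slices are isometric. In particular, it is not a steady soliton.
\end{theorem}

This comes from a general construction of collapsed ancient solutions. Known examples in dimension three include Fateev's solutions \cite{Fateev,BKN}, Lai's flying wing solitons \cite{Lai1,Lai2}, and the pancake of Bourni, Buttsworth, Lafuente and Langford \cite{BBLL}. On a large scale a flying wing looks like a planar sector and the pancake looks like a disc. In both cases there is a circle over each interior point, and near the edge the circle closes up as in the cigar soliton. We show that any convex polygon can play this role, as can any convex polyhedron in higher dimensions, provided it contains no line.

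Let $\nu_1,\dots,\nu_N$ be unit vectors spanning $\R^{n-1}$, let $b_1,\dots,b_N\in\R$, and put
\begin{equation}\label{depth}
\begin{gathered}
D(x,t):=\min_i\,(\nu_i\cdot x-b_i)-2t\ ,\qquad P_t:=\{x: D(x,t)\ge0\}\ ,\\
T_*:=\sup\{t:P_t\ne\emptyset\}\ .
\end{gathered}
\end{equation}
The facets of $P_t$ move inward at speed $2$. We have $T_*=\infty$ when the $\nu_i$ lie in an open half-space.

\begin{theorem}[Existence]\label{thm2}
Let $n\ge3$. There are a constant $C$, depending only on $n$ and the $\nu_i$, and a complete Ricci flow $(M^n,g(t))$, $-\infty<t<T_*-C$, with positive curvature operator and $|\Rm|\le C$. It is invariant under an action of $O(2)$, whose generator has length $r$. There are maps $u_t:M\to\R^{n-1}$ such that
\begin{enumerate}
\item[(a)] $d_t(p,q)-C\le|u_t(p)-u_t(q)|\le d_t(p,q)$ for all $p,q\in M$, and the Hausdorff distance between $u_t(M)$ and $P_t$ is at most $C$;
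\item[(b)] $C^{-1}e^{-2D(u_t,t)}\le 1-r^2\le Ce^{-2D(u_t,t)}$ and $R\le Ce^{-D(u_t,t)}$.
\end{enumerate}
The manifold $M$ is diffeomorphic to $S^n$ if the $P_t$ are bounded, and to $\R^n$ otherwise.
\end{theorem}

The errors here do not grow with $|t|$, which allows us to tell solutions and time slices apart.

\begin{theorem}[Distinctness]\label{thm3}
Consider solutions as in Theorem \ref{thm2}, each built from a list of distinct normals.
\begin{enumerate}
\item[(a)] If two of them agree up to isometry, time translation and parabolic rescaling, then their sets of normals differ by an element of $O(n-1)$.
\item[(b)] If $T_*=\infty$ and no $V\in\R^{n-1}$ satisfies $\nu_i\cdot V=2$ for all $i$, then no two time slices are isometric.
\end{enumerate}
\end{theorem}

\begin{remark}
By part (a), every sphere $S^n$ with $n\ge3$ carries families of inequivalent ancient solutions with positive curvature operator which depend on arbitrarily many parameters. By contrast, the only noncollapsed ancient solutions on $S^3$ are the round one and Perelman's \cite{BDS}.
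\end{remark}

The simplest case of part (b) is a quadrant of the plane with its corner cut off. The bounded side shrinks and disappears at a finite time. One may picture two flying wings which approach each other and merge, although we do not identify the limits as $t\to\pm\infty$.

Our starting point is the method of Bahuaud and Woolgar \cite{BW}, which goes back to \cite{OW}. They describe a rotationally symmetric flow by the area radius $r$ of the orbits and the function $f=1/|\nabla r|$. This function obeys a single scalar parabolic equation, singular at the fixed point, and the maximum principle preserves the comparison $f\le1$ with flat space. We apply this idea to circle orbits over a base of arbitrary dimension. There $f$ obeys a scalar differential inequality, and the model for comparison is the cigar. The resulting bound $f\ge(1-r^2)^{-1}$ acts as a sharp speed limit for the axis of symmetry. Polyhedra are suggested by \cite{BLT}, and approximation by old compact solutions is used both there and in \cite{BBLL}. Mean curvature flow, however, has an ambient space in which to place barriers, and Ricci flow does not. We use solutions of the heat equation as coordinates instead.

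Section 2 collects background material, and Section 3 sets up the compact approximating flows. In Section 4 we bound $f$ and deduce that the axis does not run ahead of $\partial P_t$. Section 5 shows that the curvature decays away from the axis. In Section 6 we prove that the axis does not lag behind $\partial P_t$, and we obtain a global curvature bound. The three theorems are proved in Section 7.

\subsection{Conventions}
We write $R$ for the scalar curvature, $d_t$ and $B_t$ for distances and balls of $g(t)$, and $\Box:=\partial_t-\Delta_{g(t)}$. The letters $C$ and $c$ denote positive constants which may change from line to line. They depend only on $n$ and the list of normals, and never on the $b_i$ or on the initial time of an approximating flow.

\section{Flows with a circle symmetry}

\subsection{Definitions}
Let $O(2)$ act on $S^n\subset\R^{n-1}\times\mathbb{C}$ through the second factor. The quotient is a closed disc $B$, called the \emph{base}. Its boundary is the fixed point set, called the \emph{axis}. An invariant metric has the form
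\begin{equation}
g=g_B+r^2d\theta^2\ ,\qquad \theta\in\R/2\pi\mathbb{Z}\ .
\end{equation}
We identify $B$ with the totally geodesic slice $\theta=0$. The functions $r^2$ and $|\nabla r|^2$ are smooth on $S^n$, and $|\nabla r|=1+O(r^2)$ at the axis. Put $e_0=r^{-1}\partial_\theta$, and call a vector \emph{horizontal} if it is orthogonal to $e_0$. The field $e_0$ is parallel along horizontal curves, and for horizontal $Y$ the curvature operator satisfies
\begin{equation}\label{mixed}
\Rm(e_0\wedge Y)=-r^{-1}\,e_0\wedge\nabla_Y\nabla r\ .
\end{equation}

The flow \eqref{rf} preserves the symmetry, and $\partial_tr=-r\Ric(e_0,e_0)=\Delta_Br$. Since $\Delta=\Delta_B+r^{-1}\nabla r\cdot\nabla$ on invariant functions, we have
\begin{equation}\label{caloric}
\Box\log r=0\qquad\text{off the axis.}
\end{equation}
The flow also preserves $\Rm\ge0$ \cite{H86}. Under this condition $g(t)$ is nonincreasing, $r$ is concave along geodesics of $B$, $|\Rm|\le CR$, and
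\begin{equation}\label{Rev}
\Box R=2|\Ric|^2\le R^2\ .
\end{equation}

\subsection{Standard results}
The first two results are local and do not require completeness. The first is Corollary 11.6 of Perelman \cite{Perelman} (see also \cite[Section 45]{KL}), combined with Bishop--Gromov volume comparison.

\begin{theorem}[Perelman]\label{perelman}
Let $g(t)$, $t\in[t_0,t_1]$, be an $n$-dimensional Ricci flow with $\Rm\ge0$. If $B_{t_1}(q,a)$ is relatively compact and has volume at least $va^n$, then
\[
R(q,t_1)\le \frac{C(n,v)}{\min\{a^2,t_1-t_0\}}\ .
\]
\end{theorem}

\begin{theorem}[Chen {\cite[Section 3]{Chen}}]\label{chen}
Let $g(t)$, $t\in[t_0,t_1]$, be an $n$-dimensional Ricci flow for which all the balls $B_t(p,a)$ are relatively compact. Suppose that $|\Rm|\le a^{-2}$ on $B_{t_0}(p,a)$ at time $t_0$, and that $|\Rm|\le\alpha/(t-t_0)$ on $B_t(p,a)$ for $t>t_0$. Then $|\Rm|(p,t_1)\le C(n,\alpha)a^{-2}$.
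\end{theorem}

We also need a fact about linear inequalities.

\begin{theorem}[Hoffman \cite{Hoffman}]\label{hoffman}
There is a constant $\Lambda$, depending only on the $\nu_i$, with the following property. If the set $\{y:\nu_i\cdot y\ge\beta_i\text{ for all }i\}$ is nonempty, then its distance from any point $x$ is at most $\Lambda\max_i(\beta_i-\nu_i\cdot x)_+$.
\end{theorem}

\subsection{Solutions of the heat equation}
The next lemma is a variant of an estimate of Bamler and Zhang \cite{BZ}.

\begin{lemma}\label{heat}
Let $\Box\varphi=0$ along a Ricci flow with $R\ge0$ on a closed manifold. If initially $|\nabla\varphi|\le1$ and $|\Delta\varphi|\le K\sqrt R$, where $K\ge1$, then $|\nabla\varphi|\le1$ and $|\Delta\varphi|\le K\sqrt{2R}$ at all later times.
\end{lemma}

\begin{proof}
We have $\Box|\nabla\varphi|^2=-2|\nabla^2\varphi|^2$, which gives the first claim, and $\Box\Delta\varphi=2\langle\Ric,\nabla^2\varphi\rangle$. For each $a>0$ it follows that
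\[
\Box\Big(\pm\Delta\varphi+a|\nabla\varphi|^2-\frac{K^2R}{4a}\Big)\le 2|\Ric||\nabla^2\varphi|-2a|\nabla^2\varphi|^2-\frac{K^2}{2a}|\Ric|^2\le0\ .
\]
The expression in brackets is initially at most $2a$. Hence $|\Delta\varphi|\le2a+K^2R/(4a)$ at all times. Now minimize over $a$.
\end{proof}

\section{The approximating flows}

\subsection{Introduction}
In Sections 3--6 we assume that the polyhedra $P_t$ are bounded, so that $\max D(\cdot,t)=2(T_*-t)$. Repeated normals are allowed. We fix an initial time $t_0\le T_*-C_0$, where $C_0$ is a large constant which will be increased finitely many times.

The model for the geometry near the axis is the cigar $ds^2+\tanh^2\!s\,d\theta^2$. It satisfies $|\nabla r|=1-r^2$, and its tip advances at speed $2$. For a metric with $r<1$ we therefore define
\begin{equation}
Z:=1-r^2\ ,\qquad h:=-\tfrac12\log Z\ .
\end{equation}
The function $h$ is smooth and nonnegative, and it vanishes exactly on the axis. On the cigar it differs from $s$ by a bounded amount.

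\subsection{Initial data}
The cigar is the surface of revolution in $\R^3$ whose height $z(r)$, $0\le r<1$, is given by
\begin{equation}\label{profile}
z(0)=0\ ,\qquad z'=\frac{r\sqrt{1+Z}}{Z}\ .
\end{equation}
Direct computation gives
\begin{equation}\label{zfacts}
1+(z')^2=Z^{-2}\ ,\qquad Z^{-1}\le z'/r\le z''\le CZ^{-2}\ ,\qquad 0\le z-h\le\tfrac14\ .
\end{equation}
The last of these follows from $0\le z'-h'\le r/2$. Define
\begin{equation}
m(x):=1-6\log\sum_i\exp\big(-\tfrac16(\nu_i\cdot x-b_i-2t_0)\big)\ .
\end{equation}
This function is smooth and concave, with $|dm|\le1$, $|d^2m|\le1$, and
\begin{equation}\label{mD}
D(x,t_0)-6\log N\le m(x)-1\le D(x,t_0)\ .
\end{equation}
Our initial manifold is the hypersurface
\begin{equation}
M:=\{(x,\zeta)\in\R^{n-1}\times\mathbb{C}: z(|\zeta|)=m(x)\}\ ,
\end{equation}
with the induced metric $g(t_0)$. It is the smooth boundary of a compact convex body, so it is a sphere with $\Rm\ge0$. We have $r=|\zeta|$, and the coordinate $x$ identifies the base with the convex set $\{m\ge0\}$.

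\begin{lemma}\label{initial}
The metric $g(t_0)$ has the following properties.
\begin{enumerate}
\item[(i)] $|\nabla r|\le Z$ and $h>m-1$.
\item[(ii)] $R\le Ce^{-2D(x,t_0)}$, and there is a constant $K\ge1$ such that $|\Delta(e\cdot x)|\le K\sqrt R$ for every unit vector $e\in\R^{n-1}$.
\item[(iii)] $g_B\ge dx^2$, and a straight segment of Euclidean length $\ell$ in $\{m\ge0\}$ has $g_B$-length at most $\ell+2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $F=z(|\zeta|)-m(x)$. By \eqref{zfacts},
\[
|dF|^2=(z')^2+|dm|^2\le Z^{-2}\ ,\qquad |\nabla r|=\frac{|dm|}{|dF|}\le Z\ ,\qquad h\ge m-\tfrac14\ .
\]
This proves (i). For (iii), note that $g_B=dx^2+dr^2$. The function $r=z^{-1}(m)$ is concave with values in $[0,1)$, so its total variation along a segment is at most $2$.

For (ii) we first show that $|dF|\ge c/Z$. If $r\ge\frac12$, this follows from \eqref{profile}. If $r\le\frac12$, then $0\le m\le1$. By \eqref{mD} and Theorem \ref{hoffman} there is a point within Euclidean distance $C$ at which $m\ge2$. Concavity then gives $|dm|\ge c$.

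The second fundamental form is the restriction of $d^2F/|dF|$ to $TM$. The principal curvature in the direction $e_0$ is $\kappa_0=z'/(r|dF|)$, which lies in $[1,C]$. A horizontal unit vector has $r$-component at most $|\nabla r|$. So the other principal curvatures are at most
\[
(1+z''|\nabla r|^2)/|dF|\le CZ\ .
\]
Testing with the unit vector along $\nabla r$ shows that their sum is at least $z''|\nabla r|^2/|dF|\ge|\nabla r|^2$. Thus the mean curvature satisfies $H\le C$, and
\[
2|\nabla r|^2\le2\kappa_0(H-\kappa_0)\le R\le CZ\ .
\]
The upper bound for $R$ in (ii) follows from (i) and \eqref{mD}. Finally, the $x$-component of the unit normal has length $|\nabla r|$, so $|\Delta(e\cdot x)|\le H|\nabla r|\le C\sqrt R$.
\end{proof}

Let $g(t)$, $t\in[t_0,T)$, be the maximal Ricci flow with this initial metric. It has $\Rm\ge0$ and $r<1$. We keep $x:M\to\R^{n-1}$ as a time-independent map, and we let $u$ be the solution of
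\begin{equation}
\Box u=0\ ,\qquad u(\cdot,t_0)=x\ .
\end{equation}
Lemma \ref{heat} applies to $e\cdot u$ for every unit vector $e$. Hence $u(\cdot,t)$ is $1$-Lipschitz and
\begin{equation}\label{speed}
|\partial_tu|\le K\sqrt{2R}\ .
\end{equation}
Put
\begin{equation}
L_i:=\nu_i\cdot u-b_i-2t\ ,\qquad L:=\min_iL_i=D(u,t)\ .
\end{equation}
Then $\Box L_i=-2$ and $|\nabla L_i|\le1$. Until the end of Section 6, $D$ without arguments means $D(x,t)$. Thus $D$ measures the depth of a point by its initial position, and $L$ measures it by its current one.

\section{Uniform control of $f$ and $r$}

\subsection{Comparison with the cigar}
We first show that $f=1/|\nabla r|$ never drops below its value on the cigar at the same radius.

\begin{proposition}\label{gradient}
We have $|\nabla r|\le1-r^2$ on $M\times[t_0,T)$.
\end{proposition}

\begin{proof}
Let $w=\log r$ and $\xi=|\nabla w|=1/(rf)$. By \eqref{caloric} we have $\Box\xi^2=-2|\nabla^2w|^2$. Where $\xi>0$,
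\[
\nabla^2w(e_0,e_0)=\xi^2\ ,\qquad \nabla^2w(\nabla w/\xi,\cdot)=d\xi\ ,
\]
so $|\nabla^2w|^2\ge\xi^4+|\nabla\xi|^2$. Therefore
\begin{equation}
\Box\xi\le-\xi^3\ .
\end{equation}
The function $G=e^{-w}-e^w=Z/r$ is positive, and \eqref{caloric} gives $\Box G=-\xi^2G$. Hence
\begin{equation}\label{xiG}
\Box(\xi-G)\le-\xi^2(\xi-G)
\end{equation}
wherever $r>0$ and $\xi>0$. Both $\xi$ and $G$ are singular on the axis. Their difference, however, is $(|\nabla r|-1+r^2)/r=O(r)$, so it extends continuously by zero. It is initially nonpositive by Lemma \ref{initial}. A positive maximum over $M\times[t_0,t_1]$, $t_1<T$, would therefore occur off the axis, after time $t_0$, and at a point where $\xi>0$. This contradicts \eqref{xiG}.
\end{proof}

From \eqref{caloric} we have $\Box Z=4|\nabla r|^2$, and so
\[
\Box h=-2\,\frac{|\nabla r|^2}{Z^2}\ ,\qquad |\nabla h|=\frac{r|\nabla r|}{Z}\ .
\]
Since $r^2+Z=1$, Proposition \ref{gradient} yields three inequalities, valid on all of $M$:
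\begin{equation}\label{hineq}
|\nabla h|\le r\ ,\qquad \Box h\ge-2\ ,\qquad \Box h\ge-2|\nabla h|^2-2Z\ .
\end{equation}

\subsection{The axis does not run ahead}
The second inequality in \eqref{hineq} is effective near a single facet. The third is effective deep in the interior, where several facets may compete. The barrier below uses both.

\begin{proposition}\label{barrier}
We have $h\ge L-C_1$ on $M\times[t_0,T)$, where $C_1=6\log N+2N^2$.
\end{proposition}

\begin{proof}
Define
\[
S:=-6\log\sum_ie^{-L_i/6}\ ,\qquad \eta:=\sum_{i<j}e^{-(L_i+L_j)/7}\ ,\qquad \Phi:=S-\tfrac72\eta\ .
\]
Where $L\ge0$ we have $\Phi\ge L-C_1$, and where $L<0$ the claim is trivial. So it suffices to show that $h>\Phi$. This holds at time $t_0$ by Lemma \ref{initial}(i).

The weights $\omega_i=e^{(S-L_i)/6}$ sum to $1$, and $\nabla S=\sum\omega_i\nabla L_i$. Put
\[
\sigma:=\sum_i\omega_i|\nabla L_i|^2-|\nabla S|^2=\sum_{i<j}\omega_i\omega_j|\nabla L_i-\nabla L_j|^2\ .
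\]
Then $\Box S=-2+\sigma/6$ and $|\nabla S|^2\le1-\sigma$. Since the $\ell^{7/6}$ norm is bounded by the $\ell^1$ norm,
\begin{equation}\label{sigma}
\sigma\le4e^{S/3}\sum_{i<j}e^{-(L_i+L_j)/6}\le4e^{S/3}\eta^{7/6}\ .
\end{equation}
Moreover $\Box\eta\ge(\frac47-\frac4{49})\eta$ and $|\nabla\eta|\le\frac27\eta$. Hence
\begin{equation}\label{Phi}
\Box\Phi\le-2+\frac\sigma6-\eta\ ,\qquad |\nabla\Phi|\le\sqrt{1-\sigma}+\eta\ .
\end{equation}

Suppose that $h-\Phi$ vanishes for the first time at some point. At that point $\nabla h=\nabla\Phi$ and $\Box h\le\Box\Phi$. The inequality $\Box h\ge-2$ gives
\begin{equation}\label{etasigma}
\eta\le\frac\sigma6\le\frac16\ .
\end{equation}
In particular $|\nabla h|^2\le1-\sigma+3\eta$. The last inequality in \eqref{hineq} then gives
\[
2Z\ge2-\frac\sigma6+\eta-2(1-\sigma+3\eta)=\frac{11}6\sigma-5\eta\ge6\eta\ .
\]
At this point $S=h+\frac72\eta\le h+\frac7{12}$, so
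\[
e^{S/3}\le e^{7/36}Z^{-1/6}\le e^{7/36}(3\eta)^{-1/6}\ .
\]
By \eqref{sigma}, $\sigma\le4e^{7/36}3^{-1/6}\eta<5\eta$. This contradicts \eqref{etasigma}.
\end{proof}

\section{Decay of the curvature}

\noindent Proposition \ref{barrier} keeps the axis away from points of large depth. Near such points we can unwrap the circle, and the geometry becomes noncollapsed on a large scale. This rules out concentrations of curvature other than the one along the axis. Set
\[
C_2:=\log N+2\ ,\qquad \mu:=\frac1{8K^2}\ ,\qquad \Omega_t:=\{p\in M:D(x(p),t)\ge A\}\ ,
\]
where $A$ is to be chosen. The sets $\Omega_t$ are compact and decrease as $t$ increases.

\begin{proposition}\label{decay}
There is a constant $A$ such that, for $t\in[t_0,T)$ with $t\le T_*-A$, we have on $\Omega_t$
\begin{equation}\label{dec}
|u-x|\le C_2\ ,\qquad R\le Ce^{A-D}\ ,\qquad \int_{t_0}^tR\,ds\le C_2\ .
\end{equation}
\end{proposition}

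\begin{proof}
All constants in this proof are independent of $A$. Suppose that
\begin{equation}\label{boot}
R\le\mu\quad\text{and}\quad|u-x|\le C_2\quad\text{on }\Omega_t\text{ for all }t\in[t_0,t_1]\ ,
\end{equation}
where $t_1<T$ and $t_1\le T_*-A$. For large $A$ these inequalities hold strictly at time $t_0$. We will show that \eqref{boot} implies \eqref{dec}, and that both inequalities in \eqref{boot} are then strict. The proposition follows by continuity.

\smallskip
\emph{Step 1: exponential decay.} The function $E=\sum_ie^{-L_i}$ satisfies $\Box E\ge E$. On $\Omega_t$ we have $\Box R\le R$, by \eqref{Rev} and \eqref{boot}, and also $|L-D|\le C_2$. The inequality $R\le\mu e^{A+C_2}E$ holds where $D=A$. For large $A$ it also holds at time $t_0$, by Lemma \ref{initial}(ii). By the maximum principle it holds on $\Omega_t$ for all $t\le t_1$. Therefore
\[
R\le\mu\min\{1,e^{A+C_3-D}\}\ ,\qquad C_3:=2C_2+\log N=3C_2-2\ .
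\]
At a fixed point of $M$ the depth $D$ decreases at rate $2$. Integrating in time and using \eqref{speed}, we find that on $\Omega_t$
\[
|u-x|\le\frac14\int_0^\infty\min\{1,e^{(C_3-y)/2}\}\,dy=\frac34C_2\ ,\qquad\int_{t_0}^tR\,ds\le\frac\mu2(C_3+1)\le C_2\ .
\]
This gives \eqref{dec}. In particular, the volume form on $\Omega_t$ is at least $e^{-C_2}$ times its initial value.

\smallskip
\emph{Step 2: volume.} Let $p\in\Omega_t\cap B$ with $t\le t_1$, and let $s\in[t_0,t]$. Then $L(p,s)\ge A-C_2$, while $L\le C_1$ on the axis by Proposition \ref{barrier}. So for large $A$ the $g(s)$-distance from $p$ to the axis exceeds $A/2$. Lift the flow to the cover $\operatorname{int}B\times\R$ of the complement of the axis, and put $\tilde p=(p,0)$. The ball $B_s(\tilde p,A/2)$ is relatively compact in this cover.

Let $\epsilon=1/(16(\Lambda+2))$. Since $\max D(\cdot,s)\ge2A$, Theorem \ref{hoffman} provides $y\in\R^{n-1}$ with
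\[
D(y,s)\ge A+\epsilon A\ ,\qquad |y-x(p)|\le\Lambda\epsilon A\ .
\]
The subset $U=\{|x-y|<\epsilon A,\ |\theta|<\epsilon A\}$ of the cover lies over $\Omega_s$. By Lemma \ref{initial}(iii), and because the metric is nonincreasing,
\[
U\subset B_{t_0}(\tilde p,A/16+2)\subset B_s(\tilde p,A/8)\ .
\]
Initially $r\ge\frac12$ on $U$ and $g_B\ge dx^2$. Step 1 thus gives $\Vol_{g(s)}U\ge cA^n$.

\smallskip
\emph{Step 3: improvement of the curvature bound.} If $q\in B_s(\tilde p,A/8)$, then $B_s(q,A/4)$ is relatively compact and contains $U$. By Theorem \ref{perelman},
\begin{equation}\label{loc}
|\Rm|(q,s)\le\frac{C}{\min\{A^2,s-t_0\}}\ .
\end{equation}
If $t-t_0\ge A^2$, this gives $R(p,t)\le CA^{-2}$. If $t-t_0<A^2$, the same bound follows from \eqref{loc} and Theorem \ref{chen} with $a=A/8$, since initially $|\Rm|\le Ce^{-A}$ on $B_{t_0}(\tilde p,A/8)$. So $R\le\mu/2$ on $\Omega_t$ once $A$ is large.
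\end{proof}

From now on $A$ is fixed, constants may depend on it, and $C_0\ge A$.

\section{Evolution of the axis}

\subsection{The axis does not lag behind}
Rotating a curve which joins a point to the axis produces a disc of area $2\pi\int r\,ds$. The least such area decreases at a definite rate, as in Hamilton's argument with minimal discs \cite{H99}. The rate is exactly the one allowed by Proposition \ref{barrier}, up to an integrable error.

\begin{lemma}\label{area}
For $t\in[t_0,T)$ with $t\le T_*-A$, we have $h\le D+C$ on $\Omega_t$.
\end{lemma}

\begin{proof}
Fix $p\in\Omega_t\cap B$. For small $\epsilon>0$ let $\Sigma=\{r(\cdot,t_0)\le\epsilon\}\subset B$. For $\tau\in[t_0,t]$ let $\mathcal A(\tau)$ be the distance from $p$ to $\Sigma$ in the metric $r^2g_B(\tau)$. This is a Lipschitz function of $\tau$. Choose $i$ realizing the minimum in $D(x(p),t_0)$ and move from $x(p)$ in the direction $-\nu_i$. By \eqref{mD} and Lemma \ref{initial}(iii), this gives $\mathcal A(t_0)\le D(x(p),t_0)+3$.

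At time $\tau$, let $\gamma$ be a minimizer running from $q\in\partial\Sigma$ to $p$, parametrized by $g(\tau)$-arclength. It leaves $\partial\Sigma$ orthogonally and satisfies $\nabla_{\gamma'}\gamma'=(\nabla r)^\perp/r$. Hence $\nabla^2r(\gamma',\gamma')\le(r\circ\gamma)''$. All sectional curvatures are nonnegative, so \eqref{mixed} gives, along the fixed curve $\gamma$,
\[
\partial_\tau(r\,ds)=-\big(\Ric(e_0,e_0)+\Ric(\gamma',\gamma')\big)\,r\,ds\le2\nabla^2r(\gamma',\gamma')\,ds\le2(r\circ\gamma)''\,ds\ .
\]
It follows that, for almost every $\tau$,
\[
\mathcal A'(\tau)\le2|\nabla r|(p,\tau)-2\langle\nabla r,\gamma'\rangle(q,\tau)\ .
\]
The ratio $r/r(\cdot,t_0)$ is smooth and positive on $M\times[t_0,t]$, and $|\nabla r|=1$ on the axis. So $\langle\nabla r,\gamma'\rangle(q,\tau)\to1$ as $\epsilon\to0$, uniformly in $\tau$. By Propositions \ref{gradient}, \ref{barrier} and \ref{decay},
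\[
|\nabla r|(p,\tau)\le e^{-2h(p,\tau)}\le Ce^{-2D(x(p),\tau)}\ ,
\]
whose integral over $[t_0,t]$ is at most $C$. Thus
\[
\mathcal A(t)\le D(x(p),t_0)-2(t-t_0)+C+o(1)=D(x(p),t)+C+o(1)\ .
\]
Finally, $|\nabla h|\le r$ gives $h(p,t)\le\mathcal A(t)+\max_\Sigma h(\cdot,t)$. Let $\epsilon\to0$.
\end{proof}

\subsection{Long-time existence}

\begin{proposition}\label{uniform}
If $C_0$ is large enough, then $T>T_*-C_0$, and the following hold for $t\in[t_0+1,T_*-C_0]$.
\begin{enumerate}
\item[(i)] $|\Rm|\le C$, and every unit ball has volume at least $c$.
\item[(ii)] Conclusions (a) and (b) of Theorem \ref{thm2} hold with $u_t=u(\cdot,t)$.
\item[(iii)] If $L(p,t)\ge C$, then every horizontal geodesic from $p$ of length at most $cL(p,t)$ is minimizing.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $t<T$ and $t\le T_*-C_0$. We first claim that
\begin{equation}\label{near}
d_t(q,\Omega_t)\le C\qquad\text{for all }q\in M\ .
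\end{equation}
It suffices to work in $B$. By Lemma \ref{area} there is a constant $C_4$ with $h\le C_4$ on $\partial\Omega_t$. Let $q\notin\Omega_t$, and let $p\in\Omega_t$ be a nearest point. For large $C_0$, Theorem \ref{hoffman} and Lemma \ref{initial}(iii) give a point $p'\in\Omega_t$ with
\[
D(x(p'),t)\ge C_1+C_2+C_4+1\ ,\qquad d_t(p,p')\le C_5\ ,
\]
where $C_5$ is another constant. Then $h(p')\ge C_4+1$ by Propositions \ref{barrier} and \ref{decay}. A minimizing geodesic from $p'$ to $q$ meets $\partial\Omega_t$ at some point $p''$. Since
\[
d_t(p'',q)\ge d_t(p,q)\ge d_t(p',q)-C_5\ ,
\]
we have $d_t(p',p'')\le C_5$. Also $r(p')-r(p'')\ge c$. Along this geodesic $r$ is concave with values in $[0,1)$, so its length is at most $C_5/c$. This proves \eqref{near}.

By \eqref{near} and Theorem \ref{hoffman}, every point of $M$ is within distance $C$ of the part of $M$ lying over some Euclidean unit ball in $\{D\ge A\}$. That part has diameter at most $C$, and by \eqref{dec} it has volume at least $c$. By Bishop--Gromov, every unit ball has volume at least $c$. Theorem \ref{perelman} now gives $|\Rm|\le C/\min\{1,t-t_0\}$. So the flow continues beyond $T_*-C_0$, and (i) holds.

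For $p,q\in\Omega_t$, Lemma \ref{initial}(iii) and \eqref{dec} give
\[
d_t(p,q)\le d_{t_0}(p,q)\le|x(p)-x(q)|+2+\pi\le|u(p,t)-u(q,t)|+C\ .
\]
By Theorem \ref{hoffman}, the set $x(\Omega_t)=\{D(\cdot,t)\ge A\}$ is within Hausdorff distance $C$ of $P_t$. Together with \eqref{dec}, \eqref{near} and the Lipschitz bound for $u$, these facts prove (a). On $\Omega_t$, conclusion (b) follows from Propositions \ref{barrier} and \ref{decay} and Lemma \ref{area}. Off $\Omega_t$, the $1$-Lipschitz functions $h$ and $L$ are bounded by \eqref{near}, and $R$ is bounded by (i). So (b) holds there as well.

For (iii), let $\lambda=L(p,t)$ be large. By what we have just shown, $p\in\Omega_t$. On the ball of radius $\lambda/4$ about $p$ in $B$ we have $L\ge3\lambda/4$. This ball therefore misses the axis and has curvature at most $\lambda^{-2}$. It contains the set $\{|x-x(p)|<\lambda/4-2\}$, which lies in $\Omega_t$. By \eqref{dec} and $r<1$, its $(n-1)$-dimensional volume is at least $c\lambda^{n-1}$. The estimate of Cheeger, Gromov and Taylor \cite{CGT} then bounds the injectivity radius of $B$ at $p$ below by $c\lambda$. Horizontal lifts of minimizing geodesics of $B$ are minimizing in $M$.
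\end{proof}

\section{Proofs of the main theorems}

\subsection{Proof of Theorem \ref{thm2}}

\begin{proof}
For a large integer $J$, adjoin to the inequalities defining $P_t$ the inequalities $\pm x_k+J\ge2t$, $k=1,\dots,n-1$. The resulting polyhedra $P^J_t$ are bounded, and their normals do not depend on $J$. As $J\to\infty$ their extinction times tend to $T_*$, and their depth functions eventually agree with $D$ on any compact set. Let $(M_J,g_J(t))$ be the corresponding flows, with $t_0=-J$. Proposition \ref{uniform} applies to them with constants independent of $J$.

Fix $\bar t<T_*-C_0$ and $\bar x\in P_{\bar t}$, and choose $p_J\in M_J$ with $|u(p_J,\bar t)-\bar x|\le C$. By Hamilton's compactness theorem \cite{H95}, a subsequence of the pointed flows converges to a complete flow $(M,g(t))$, $t<T_*-C_0$, with $\Rm\ge0$ and $|\Rm|\le C$. The maps $u$ are uniformly Lipschitz in space and, by \eqref{speed}, in time. The orbits of $O(2)$ have diameter at most $\pi$. After passing to a further subsequence, the maps, the actions and their generators therefore converge. The limiting generator is hypersurface orthogonal, so $g(t)$ is locally a warped product where $r>0$.

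Parts (ii) and (iii) of Proposition \ref{uniform} pass to the limit. For the Hausdorff estimate, note that a point of $M_J$ whose image lies near a given point of $P_t$ stays at bounded distance from $p_J$, by the first inequality in (a).

It remains to show that $\Rm>0$. Suppose not. By the strong maximum principle \cite[Section 8]{H86}, there are times $t\to-\infty$ at which the image of $\Rm$ is a proper Lie subalgebra of $\mathfrak{so}(n)$, invariant under parallel transport. Since the normals span, $P_{\bar t}$ has a vertex $y$. For such a time $t$, put $\lambda=D(y,t)=2(\bar t-t)$, and choose $p\in M$ with $|u_t(p)-y|\le C$. By (b), $r(p)>0$ once $\lambda$ is large.

The bivectors $e_0\wedge Y$, with $Y$ horizontal, generate $\mathfrak{so}(n)$, so they do not all lie in the image of $\Rm$. By \eqref{mixed}, there is a horizontal unit vector $Y$ at $p$ with $e_0\wedge Y\in\ker\Rm$. Let $\gamma:\R\to M$ be the geodesic with $\gamma'(0)=Y$. The kernel is parallel, and so is $e_0\wedge\gamma'$. Hence $(r\circ\gamma)''=0$ as long as $r>0$. Since $r<1$, the function $r\circ\gamma$ must be constant. By (b), it follows that $D(u_t\circ\gamma,t)\ge\lambda-C$.

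By Proposition \ref{uniform}(iii), $\gamma$ is minimizing on $[-\ell,\ell]$ with $\ell=c\lambda$. The vectors $a_\pm=u_t(\gamma(\pm\ell))-y$ therefore satisfy
\[
|a_\pm|\le\ell+C\ ,\qquad|a_+-a_-|\ge2\ell-C\ ,\qquad\nu_i\cdot a_\pm\ge-C\ ,
\]
where the last inequality holds for every $i$ whose constraint is an equality at $y$. As $t\to-\infty$ along a subsequence, $a_\pm/\ell\to\pm e$ for some unit vector $e$. Then $e$ is orthogonal to all these $\nu_i$. This is impossible, because $y$ is a vertex. Hence $\Rm>0$.

If the $P_t$ are bounded, then $M$ is compact by (a). Being a smooth limit of spheres, it is diffeomorphic to $S^n$. Otherwise $M$ is noncompact and positively curved, and so it is diffeomorphic to $\R^n$ \cite{GM}.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
We use an elementary fact about polyhedra.

\begin{lemma}\label{poly}
Let $X=\{x:\nu_i\cdot x\ge\beta_i\text{ for all }i\}$ and $X'$ be convex polyhedra in $\R^{n-1}$ with nonempty interiors, at Gromov--Hausdorff distance zero from each other. Then $X'$ is congruent to $\{x:\nu_i\cdot x\ge\beta_i\text{ for }i\in I\}$ for some set $I$ of indices.
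\end{lemma}

\begin{proof}
Fix $x'\in X'$. There are points $x_j\in X$ such that $(X,x_j)\to(X',x')$ in the pointed sense. We may assume that each $\nu_i\cdot x_j$ converges in $[\beta_i,\infty]$. Let $I$ be the set of indices with a finite limit. The image of a linear map is closed, so there is a point $y$ with $\nu_i\cdot x_j\to\nu_i\cdot y$ for all $i\in I$. Then $X-x_j$ converges to $\{x:\nu_i\cdot(x+y)\ge\beta_i\text{ for }i\in I\}$, which is thus isometric to $X'$. An isometry between convex sets with nonempty interior extends to a rigid motion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
By Theorem \ref{hoffman}, as $t\to-\infty$ the sets $|t|^{-1}P_t$ converge in Hausdorff distance to
\[
Q:=\{x:\nu_i\cdot x\ge-2\text{ for all }i\}\ .
\]
The hyperplanes $\nu_i\cdot x=-2$ are distinct and tangent to a common sphere, so each of them carries a facet of $Q$. By Theorem \ref{thm2}(a), the Gromov--Hausdorff distance between $(M,t^{-2}g(t))$ and $Q$ tends to zero.

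If two solutions are related as in (a), the corresponding polyhedra $Q$ and $Q'$ are at distance zero after one of them is dilated. Applying Lemma \ref{poly} in both directions shows that their sets of facet normals are congruent.

For (b), suppose that $g(s)$ and $g(s-\tau)$ are isometric, where $\tau>0$. By backward uniqueness for complete flows of bounded curvature \cite{Kotschwar}, $g(s)$ is isometric to $g(t_k)$ for every $t_k=s-k\tau$, $k\in\mathbb{N}$. So $Q$ is also the limit of $(M,t_k^{-2}g(s))$. By Theorems \ref{thm2}(a) and \ref{hoffman}, this sequence converges to the cone
\[
X:=\{x:\nu_i\cdot x\ge0\text{ for all }i\}\ ,
\]
which has nonempty interior because $T_*=\infty$. By Lemma \ref{poly}, $Q$ is congruent to a cone. All its facet hyperplanes therefore pass through one point, which we call $-V$. Then $\nu_i\cdot V=2$ for all $i$, contrary to the hypothesis.
\end{proof}

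\subsection{Proof of Theorem \ref{thm1}}

\begin{proof}
Take as normals the standard basis vectors $e_1,\dots,e_{n-1}$ together with
\[
\nu=\frac{e_1+\dots+e_{n-1}}{\sqrt{n-1}}\ ,
\]
and take all $b_i=0$. These vectors span $\R^{n-1}$ and lie in an open half-space. Theorem \ref{thm2} therefore gives a complete eternal solution on $\R^n$ with positive curvature operator and uniformly bounded curvature. If $e_k\cdot V=2$ for all $k$, then $\nu\cdot V=2\sqrt{n-1}\ne2$, since $n\ge3$. By Theorem \ref{thm3}(b), no two time slices are isometric.
\end{proof}

\end{document}
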